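\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\def\1{\mathbf{1}}
\def\w{\omega}
\def\pf{\noindent{\bf Proof: \,}}

\begin{document}

\title[On the $C_2$-cofiniteness of unitary VOSAs]{On the $C_2$-cofiniteness of rational unitary vertex operator superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The conjecture of Zhu and Dong-Li-Mason that rationality implies $C_2$-cofiniteness is proved for all unitary vertex operator algebras and superalgebras. In particular, every rational unitary vertex operator algebra is regular. More generally, it is shown that a unitary vertex operator superalgebra is $C_2$-cofinite if and only if its Zhu algebra is finite dimensional, and that otherwise it has uncountably many irreducible admissible modules. No assumption is made on generators, energy bounds or the convergence of characters.
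\end{abstract}
\maketitle

\section{Introduction}
Rationality and $C_2$-cofiniteness have been the two basic finiteness conditions on vertex operator algebras since Zhu used them to prove the modular invariance of characters \cite{Z}. The first says that admissible modules are completely reducible, and the second says that the vectors $a_{(-2)}b$ span a subspace $C_2(V)$ of finite codimension. Zhu conjectured that the first condition implies the second. Later, Dong, Li and Mason conjectured that a rational vertex operator algebra is regular, that is, its weak modules are direct sums of irreducible ordinary modules \cite{DLM1}. For algebras of CFT type the two conjectures are equivalent by \cite{L}, \cite{ABD}.

Little is known about these conjectures in general. It was shown in \cite{DZ} that rational vertex operator algebras are finitely generated. Recently, the conjectures were verified in \cite{SY} for certain algebras generated in low conformal weights, by identifying them with tensor products of known algebras. The difficulty is that rationality controls the Zhu algebra $A(V)$, whose associated graded algebra is only a quotient of $V/C_2(V)$, and often a proper one \cite{GG}. For this reason $C_2$-cofiniteness has remained a separate hypothesis in the main theorems of the subject, such as the modularity of the module category \cite{H} and, in the unitary case, the construction of completely rational conformal nets \cite{O}.

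Unitary vertex operator algebras were studied in \cite{DL}, \cite{CKLW}, and unitary vertex operator superalgebras were introduced by Ai and Lin \cite{AL}. The main idea of \cite{AL} is that a positive definite invariant form can do the work of a finiteness condition. By taking orthogonal complements and computing norms, Ai and Lin obtained structure theorems which had previously required $C_2$-cofiniteness. In this paper, that idea is used to obtain $C_2$-cofiniteness itself. It is proved that \emph{every rational unitary vertex operator superalgebra is $C_2$-cofinite} (Theorem \ref{main}). In fact it is enough that $A(V)$ is finite dimensional, or that there are only countably many irreducible admissible modules (Theorem \ref{equiv}). The conjectures are not settled here for non-unitary algebras.

In the first part of the paper, the analytic tools are prepared. Polynomial bounds for vertex operators and a subexponential bound for the dimensions of the weight spaces are derived from the energy inequality of Fewster and Hollands \cite{FH}. These bounds make Zhu's trace functions converge without any finiteness condition.

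In the second part, the orthogonal complement of $C_2(V)$ is studied. To a primary vector of large weight $h$ in this complement we attach a two point function on a torus, which is the square of a Hilbert-Schmidt norm. The energy inequality forces this function to grow at a rate proportional to $h$ as the torus degenerates in the channel dual to the trace. On the other hand, a polynomial relation for the conformal vector in $A(V)$ gives an approximate differential equation in that channel, with coefficients independent of $h$. The two facts are incompatible when $h$ is large. The exchange of the two cycles of the torus goes back to Cardy \cite{Ca}, and the passage from relations in $V$ to differential equations goes back to Zhu \cite{Z}.

The sections are arranged as follows: Section 2 collects the facts we need about unitary structures, Zhu algebras and the energy inequality. Section 3 contains the growth estimates. Section 4 treats the primary vectors orthogonal to $C_2(V)$. The main theorems are deduced in Section 5.

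\section{Unitary vertex operator superalgebras}
\subsection{Preliminaries}
In this subsection, we fix the notation, following \cite{AL} for the definitions. Let $V$ be a vertex operator superalgebra of central charge $c$. Its even vectors have weights in $\Z$ and its odd vectors have weights in $\frac12+\Z$. For homogeneous $a$ we write
$$Y(a,z)=\sum_n a_{(n)}z^{-n-1}=\sum_n a_nz^{-n-\wt a},$$
and we extend $a\mapsto a_n$ linearly. Thus $a_nV_m\subset V_{m-n}$ and $L(n)=\w_n$. We call $V$ {\em unitary} if it has an anti-linear involution $\phi$ and a positive definite Hermitian form $(,)$, linear in the first variable, such that
\begin{equation}\label{adjoint}
(a_nu,u')=(u,(a^*)_{-n}u'),\qquad a^*=e^{L(1)}(-1)^{L(0)+2L(0)^2}\phi(a).
\end{equation}
The following results are Theorem 3.2, Proposition 2.4 and Theorem 2.7 of \cite{AL}.
\begin{theorem}\label{AL}
(1) A unitary vertex operator superalgebra is a finite direct sum of unitary simple ones, each of which satisfies $V_0=\C\1$ and $V_n=0$ for $n<0$.\\
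(2) Unitarity passes to tensor products, with the product form, and to $\phi$-stable subalgebras containing $\w$.\\
(3) The vertex operator superalgebra of one free fermion is unitary.
\end{theorem}

Let $V$ be unitary and simple, with $(\1,\1)=1$. Then $c\geq0$, and $V$ is an orthogonal direct sum of irreducible Virasoro modules generated by {\em primary} vectors, that is, homogeneous vectors killed by all $L(m)$ with $m>0$. A primary vector $a$ of weight $d$ satisfies
\begin{equation}\label{primary}
[L(m),a_n]=((d-1)m-n)a_{m+n}.
\end{equation}
For $d\in\Z$, the map $a\mapsto a^*$ is an anti-unitary involution of the space of primary vectors of weight $d$ (cf. \cite{CKLW}). Hence this space has an orthonormal basis of {\em Hermitian} vectors, by which we mean even primary vectors with $a^*=a$. Finally, a primary vector $b$ is orthogonal to $L(-1)V$, so skew symmetry gives
\begin{equation}\label{skew}
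|(Y(a,1)u,b)|=|(Y(u,1)a,b)|
\end{equation}
for all homogeneous $a,u\in V$.

\subsection{The Zhu algebra}
We next recall some facts from \cite{Z}, \cite{KW}. Set $Y[a,z]=Y(e^{zL(0)}a,e^z-1)$. There is an operator $R$ of the form $\exp(\sum_{n>0}c_nL(n))$ such that $RY(a,z)b=Y[Ra,z]Rb$. It fixes the primary vectors, and $R\w=\w-\frac{c}{24}\1$. Set
$$k_a(z)=(2\sinh\tfrac z2)^{-2}\ \text{ for even }a,\qquad k_a(z)=(2\sinh\tfrac z2)^{-1}\ \text{ for odd }a.$$
In this coordinate, the Zhu algebra is $A(V)=V/O(V)$, where $O(V)$ is spanned by the vectors $\Res_zk_a(z)Y[a,z]b$, and the product of even vectors is $\Res_z\frac{e^z}{e^z-1}Y[a,z]b$. The class $[\w]$ is central. The simple $A(V)$-modules correspond bijectively to the irreducible admissible $V$-modules. The algebra $A(V)$ is finite dimensional if $V$ is rational, and also if $V$ is $C_2$-cofinite (see \cite{Z}, \cite{DLM2}, \cite{DZh1}, \cite{DZh2}).

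Define even vectors $w_j$ by
\begin{equation}\label{wj}
w_0=\1,\qquad w_{j+1}=\Res_z\frac{e^z}{e^z-1}Y(\w,z)w_j.
\end{equation}
Then $Rw_j$ represents $([\w]-\frac c{24})^j$. So if $[\w]$ is algebraic over $\C$, there is a relation
\begin{equation}\label{relation}
w_p=\sum_{j=0}^{p-1}\gamma_jw_j+\sum_{i}\Res_zk_{a^i}(z)Y(a^i,z)b^i
\end{equation}
with $p\geq1$, $\gamma_j\in\C$ and finitely many pairs $a^i,b^i$ of homogeneous vectors. After projecting to the even part, we may assume that $a^i$ and $b^i$ have the same parity.

Recall also that $C_2(V)$ contains $L(-1)V$ and all $a_{(-n)}b$ with $n\geq2$, and that $V/C_2(V)$ is a graded supercommutative algebra with the product $a_{(-1)}b$.

\subsection{The energy inequality}
Let $V$ be unitary and simple. Denote by $\Lambda$ the operator which acts as $l$ on every irreducible Virasoro submodule of lowest weight $l$. A vector $\psi$ in the Hilbert completion of $V$ is {\em smooth} if it lies in the domain of every power of $L(0)$. Its {\em energy density} is the smooth real function
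$$T_\psi(\theta)=\sum_{m\in\Z}(L(m)\psi,\psi)e^{im\theta}.$$
We write $\langle g\rangle$ for the mean value of a function $g$ on $\R/2\pi\Z$. The next result is the inequality of Fewster and Hollands \cite{FH}, with the lowest weight retained.

\begin{proposition}\label{qei}
Let $\psi$ be a smooth vector.\\
(1) For every smooth function $g>0$,
$$\langle gT_\psi\rangle\geq\frac{(\Lambda\psi,\psi)}{\langle1/g\rangle}-\frac c{24}\langle g'^2/g\rangle\|\psi\|^2.$$
(2) Every closed arc of length $\rho$ contains a point at which $T_\psi\geq-\frac{\pi^2c}{6\rho^2}\|\psi\|^2$.
\end{proposition}
\pf We may assume that $\langle1/g\rangle=1$, so that $g\frac d{d\theta}$ is conjugate to $\frac d{d\theta}$ by a diffeomorphism. Each irreducible summand of $V$ integrates to a projective unitary representation of the diffeomorphism group \cite{GW}. By the transformation law of the stress-energy tensor \cite{FH}, the operator with quadratic form $\langle gT_\psi\rangle$ is unitarily equivalent, on this summand, to
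$$L(0)+\frac c{24}\big(\langle g\rangle-1-\langle g'^2/g\rangle\big).$$
Since $L(0)\geq\Lambda$ and $\langle g\rangle\geq1$, we get (1). Now take $g=u^2+\epsilon$, where $u$ is real, smooth and supported in the arc, and let $\epsilon\to0$. This gives $\langle u^2T_\psi\rangle\geq-\frac c6\langle u'^2\rangle\|\psi\|^2$. The infimum of $\langle u'^2\rangle/\langle u^2\rangle$ is $\pi^2/\rho^2$, and (2) follows.\qed

\section{Growth estimates for unitary vertex operator superalgebras}
Until Theorem \ref{growth}, $V$ is a unitary simple vertex operator algebra.

\subsection{Four point functions}
In this subsection, we shall bound a four point function by a fixed number of terms of its operator product expansion. Let $0<r<1$ and $x=r^2$, and set $\psi(a,b)=r^{L(0)}Y(a,1)b$. For finitely many Hermitian vectors $a^i$ of weight $d\geq1$ and vectors $b^i\in V_l$, consider
$$\psi=\sum_i\psi(a^i,b^i),\qquad P(x)=(1-x)^{2d}\|\psi\|^2.$$

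\begin{lemma}\label{poly}
The vector $\psi$ is smooth, $P$ is a polynomial of degree at most $2d+2l$, and near $x=1$ we have
$$P(x)=x^{d+l}\sum_{k\geq0}p_k\Big(\frac{1-x}x\Big)^k,\qquad p_k=\sum_{i,j}\big((a^j_{d-k}a^i)_0b^i,b^j\big).$$
\end{lemma}
\pf By (\ref{adjoint}), the power series $\|\psi\|^2$ in $x$ is equal to
$$x^{d+l}\sum_{i,j}(Y(a^j,1)Y(a^i,x)b^i,b^j).$$
Each matrix coefficient here is the expansion of a rational function with poles only at $0,1,\infty$, and the pole at $1$ has order at most $2d$ (see \cite{FHL}). By commutativity it is $O(x^{l-d})$ at infinity. This proves the assertion on $P$. It also shows that the series converges for all $x<1$, so $\psi$ is smooth. The expansion at $x=1$ is given by associativity, since $a^j_{(2d-1-k)}a^i=a^j_{d-k}a^i$ has weight $k$.\qed

\begin{lemma}\label{diff}
Assume that $\psi\neq0$, and set $\delta=\|\psi\|^{-1}\sum_{m\geq1}\|\sum_i\psi(a^i,L(m)b^i)\|$. Then for $0<\epsilon\leq1$,
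$$\frac{xP'(x)}{P(x)}\geq-2d\epsilon^2-2|d-l|-3\delta-\frac{15c}{\epsilon^2(1-x)}.$$
\end{lemma}
\pf Set $\mu=(L(0)\psi,\psi)/\|\psi\|^2$. The left hand side is $\lambda=\mu-\frac{2dx}{1-x}$. By (\ref{primary}), for $m\geq1$,
$$L(m)\psi=r^m(L(0)-l+dm)\psi+r^m\sum_i\psi(a^i,L(m)b^i).$$
Let $\Pi(\theta)=\sum_mr^{|m|}e^{im\theta}$ be the Poisson kernel. Comparing Fourier coefficients gives $\sum_m|m|r^{|m|}e^{im\theta}=\Pi^2-\frac{1+x}{1-x}\Pi$. Therefore, up to an error of absolute value at most $2\delta$, the function $T_\psi/\|\psi\|^2$ is equal to
$$l+(\mu-l)\Pi+d\Big(\Pi^2-\frac{1+x}{1-x}\Pi\Big)=d(\Pi-1)^2+(d-l)(\Pi-1)+\lambda\Pi.$$

Consider the arc in $[0,\pi]$ on which $|\cos\theta-r|\leq\epsilon(1-r)/2$. We have $\Pi=1/(1-y)$ with $y=2r(\cos\theta-r)/(1-x)$, and $|y|\leq\epsilon/2$ on the arc. So $\Pi\geq\frac23$ and $|\Pi-1|\leq\epsilon$ there. Also $\sin^2\theta\leq3(1-r)$ on the arc, so its length $\rho$ satisfies $\rho^2\geq\epsilon^2(1-r)/3\geq\epsilon^2(1-x)/6$. We may assume that $\lambda<0$. Then Proposition \ref{qei} (2) gives
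$$d\epsilon^2+|d-l|+2\delta+\frac23\lambda\geq-\frac{10c}{\epsilon^2(1-x)},$$
and the lemma follows.\qed

\vskip.25cm
We now fix an integer $N\geq90c$ such that $e^28^{N+1}/(N+1)!\leq\frac12$. It is essential that $N$ depends only on $c$.

\begin{lemma}\label{markov}
Let $D\geq2$, and let $\mathcal P$ be a compact set of polynomials as in Lemma \ref{poly}, each with $d+l\leq D$ and $\sum_{k\leq N}|p_k|\leq B$. Assume that for every $x\in[1-\frac1D,1)$ the maximum $P^*(x)=\max_{P\in\mathcal P}P(x)$ is positive and is attained by some $P$ with
$$\frac{xP'(x)}{P(x)}\geq-D-\frac{15c}{1-x}.$$
Then $P^*(1-\frac1D)\leq50D^{90c}B$.
\end{lemma}
\pf Let $M$ and $M_0$ be the maxima of $P^*$ on $[1-D^{-1},1]$ and $[1-D^{-4},1]$, respectively. The lower right derivative of the continuous function $\log P^*$ is at least $-2D-\frac{30c}{1-x}$. Integrating up to $1-D^{-4}$, we get $M\leq e^2D^{90c}M_0$.

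Let $P\in\mathcal P$ and $0\leq y\leq D^{-4}$. The Taylor polynomial of order $N$ of $P$ at $1$, evaluated at $1-y$, has absolute value at most
$$\sum_{k\leq N}|p_k|(1+y)^D\Big(\frac y{1-y}\Big)^k\leq3B.$$
Since $\deg P\leq2D$, Markov's inequality gives $|P^{(N+1)}|\leq(8D^3)^{N+1}M$ on $[1-D^{-1},1]$. Hence
$$M_0\leq3B+\frac{8^{N+1}}{(N+1)!}D^{-N-1}M.$$
By the choice of $N$, it follows that $M\leq3e^2D^{90c}B+M/2$.\qed

\subsection{Bounds for vertex operators}
For $u\in V$, let $|u|_E$ be the largest norm of the operators $u_{m-n}:V_m\to V_n$ with $m,n\leq E$. Iterating the identity
$$\|L(-m)b\|^2=\|L(m)b\|^2+\big(2m\wt b+\tfrac c{12}(m^3-m)\big)\|b\|^2$$
gives the standard bound $|\w|_E=O((1+E)^2)$. For homogeneous $u$ we have $(L(-1)u)_n=-(n+\wt u)u_n$ and
$$(L(-2)u)_n=\sum_{m<0}L(m)u_{n-m}+\sum_{m\geq0}u_{n-m}L(m)+(n+\wt u)u_n.$$
In these products no intermediate weight exceeds both the initial and the final weight. So for any Virasoro descendant $u'$ of $u$ there are constants $C,K$ such that
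\begin{equation}\label{desc}
|u'|_E\leq C(1+E)^K|u|_E\quad\text{for all }E.
\end{equation}
Let $\mathcal W$ be a homogeneous orthonormal basis of $\oplus_{k\leq N}V_k$, and set $B(E)=\max_{w\in\mathcal W}|w|_E\geq1$.

\begin{proposition}\label{energy}
(1) For every $u\in V$, $|u|_E$ is bounded by a polynomial in $E$.\\
(2) There is a constant $K$ such that $|a|_E\leq(2+d+E)^{K(1+d)}$ for all $d,E$ and all Hermitian unit vectors $a$ of weight $d$.
\end{proposition}
\pf Let $a$ be a Hermitian unit vector of weight $d\geq1$. Let $\mathcal P$ consist of the polynomials $(1-x)^{2d}\|\psi(a,b)\|^2$, where $b$ runs over the homogeneous unit vectors of weight at most $E$. Taking $b=\1$ shows that $P^*(x)>0$. If $b$ attains the maximum at $x$, then
$$\|\psi(a,L(m)b)\|\leq\|L(m)b\|\,\|\psi(a,b)\|\qquad(m\geq1),$$
so that $\delta\leq E|\w|_E$. By Lemma \ref{diff} with $\epsilon=1$, Lemma \ref{markov} applies with $D=C_0(2+d+E)^3$, where $C_0\geq1$ depends only on $c$. For $x=1-\frac1D$ and $n\leq E$ we have $x^{-n}\leq4$, so the weight $n$ component of $Y(a,1)b$ has squared norm at most $4D^{2d}P^*(x)$. Therefore,
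\begin{equation}\label{square}
|a|_E^2\leq200D^{2d+90c}\sum_{k\leq N}|a_{d-k}a|_E.
\end{equation}
By (\ref{adjoint}) and (\ref{skew}), we have $|(a_{d-k}a,w)|=|(w_0a,a)|\leq B(d)$ for $w\in\mathcal W\cap V_k$. Hence the sum in (\ref{square}) is at most $|\mathcal W|B(d)B(E)$.

The vectors in $\mathcal W$ are linear combinations of descendants of $\1$ and of finitely many Hermitian vectors. So (\ref{desc}) and (\ref{square}) give $B(E)\leq C(1+E)^KB(E)^{1/2}$ for some constants $C,K$. Thus $B(E)$ is bounded by a polynomial. Now (2) follows from (\ref{square}), and (1) follows from (2) and (\ref{desc}).\qed

\subsection{Bounds for the weight spaces}
The same lemmas also control the number of primary vectors.
\begin{proposition}\label{dim}
There is a constant $C$ such that $\dim V_n\leq\exp(Cn^{2/3})$ for all $n$.
\end{proposition}
\pf Let $a^1,\cdots,a^q$, $q\geq1$, be an orthonormal Hermitian basis of the primary vectors of weight $d\geq1$. Take $b^i=a^i$ and $D=2d$. Then $l=d$ and $\delta=0$. The weight zero component of $\psi$ is $q\1$, so $P(\frac1D)\geq q^2/4$. Integrating Lemma \ref{diff} with $\epsilon^2=d^{-1/2}$ from $\frac1D$ to $1-\frac1D$, we get
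$$P(1-\tfrac1D)\geq\tfrac14q^2\exp\big(-2(2+15c)\sqrt d\log D\big).$$
On the other hand, we expand $a^j_{d-k}a^i$ in the basis $\mathcal W$ and use (\ref{skew}) and the Cauchy-Schwarz inequality. This gives
$$\sum_{k\leq N}|p_k|\leq\sum_{w\in\mathcal W}\sum_{i,j}|(w_0a^j,a^i)|\,|(w_0a^i,a^j)|\leq q|\mathcal W|B(d)^2.$$
By Lemma \ref{diff} with $\epsilon=1$, Lemma \ref{markov} applies to $\mathcal P=\{P\}$. Hence $P(1-\frac1D)\leq50D^{90c}q|\mathcal W|B(d)^2$. Comparing the two bounds, we obtain $\log q=O(\sqrt d\log2d)$. A primary vector has at most $\exp(O(\sqrt n))$ independent descendants of weight $n$, so the proposition follows.\qed

\begin{theorem}\label{growth}
Propositions \ref{energy} and \ref{dim} hold for every unitary simple vertex operator superalgebra $V$.
\end{theorem}
\pf Let $\mathcal F$ be the superalgebra of one free fermion, and let $f\in\mathcal F_{1/2}$ be a unit vector. By Theorem \ref{AL}, the even part of $V\otimes\mathcal F$ is a unitary simple vertex operator algebra. It contains $V_{\bar0}\otimes\1$ and $V_{\bar1}\otimes f$, and $(u\otimes\1)_n=u_n\otimes1$ for even $u$. This gives the bound for $\dim V_n$ and the bounds for even vectors. For odd $u$ we have
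$$\|u_nb\|^2\leq\big(((u^*)_{-n}u_n+u_n(u^*)_{-n})b,b\big).$$
The anticommutator is a combination of the zero modes of finitely many fixed even vectors, with coefficients polynomial in $n$. So $|u|_E$ is bounded by a polynomial as well.\qed

\begin{remark}
Polynomial energy bounds are a hypothesis in \cite{CKLW}. They are proved in \cite{HT} for the unitary vertex operator algebras which come from conformal nets, and they are contained in the results of \cite{O} for strongly rational ones. Neither assumption is available here. Diffeomorphism covariance has been used to estimate primary fields in \cite{CTW}.
\end{remark}

\section{Primary vectors orthogonal to $C_2(V)$}
Throughout this section, $V$ is a unitary simple vertex operator superalgebra.

\subsection{Trace functions}
In this subsection, we check that the basic properties of Zhu's trace functions \cite{Z} follow from Theorem \ref{growth}, and we record an estimate for elliptic functions. Set
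$$\Y(a,z)=Y(e^{zL(0)}Ra,e^z)=\sum_n(Ra)_ne^{-nz}.$$
Let $\beta>0$. Let $a^1,\cdots,a^k$ be even or odd vectors, an even number of them odd, and let $z_1,\cdots,z_k$ have distinct real parts lying in an interval of length less than $\beta$. Define
$$S(a^1,z_1;\cdots;a^k,z_k)=\pm\tr_V\Y(a^{i_1},z_{i_1})\cdots\Y(a^{i_k},z_{i_k})e^{-\beta(L(0)-c/24)},$$
where $\re z_{i_1}>\cdots>\re z_{i_k}$ and the sign is that of the permutation of the odd vectors. By Theorem \ref{growth}, the sum over all intermediate weights converges absolutely and locally uniformly in $z_1,\cdots,z_k,\beta$.

\begin{lemma}\label{trace}
As a function of $z_1$, $S$ extends meromorphically to $\C$. It is periodic under $2\pi i$ and $\beta$ if $a^1$ is even, and antiperiodic under both if $a^1$ is odd. Its poles are congruent to $z_2,\cdots,z_k$. Its Laurent expansion at $z_j$ is obtained by removing $a^1$ and replacing $a^j$ with $Y(a^1,z_1-z_j)a^j$, with the sign of moving $a^1$ past $a^2,\cdots,a^{j-1}$.
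\end{lemma}
\pf The lines $\re z_1=\re z_j$ divide the domain of $z_1$ into vertical strips. By locality, for large $n$ the function $(e^{z_1}-e^{z_j})^nS$ has the same Fourier coefficients on the two strips next to $z_j$. So its Fourier series converges across the line between them. Let $n\in\Z$, and let $m\in\Z$ or $m\in\frac12+\Z$ according to the parity of $a^1$. The residue of $e^{mz_1}(e^{z_1}-e^{z_j})^nS$ at $z_j$ is the difference of the mean values of this function on the two strips. The Jacobi identity evaluates this difference, and gives the stated Laurent expansion. The behavior under $2\pi i$ is clear, and that under $\beta$ follows from the cyclicity of the trace.\qed

\begin{lemma}\label{elliptic}
There is an absolute constant $C>1$ with the following property. Let $t\geq2$, and let $G$ be a meromorphic function which is periodic up to sign under $\Gamma=t\Z+2\pi i\Z$ and has at most $n$ poles modulo $\Gamma$, counted with multiplicity. If $|G|\leq M$ on a horizontal line, then $|G(\zeta)|\leq C^nM$ for every $\zeta$ at distance at least $1$ from the poles.
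\end{lemma}
\pf Assume that $G\neq0$. It has equally many zeros $\xi_j$ and poles $\xi_j'$ modulo $\Gamma$, and $\log|G(\zeta)|$ differs by a constant from $\sum_j(\Theta(\zeta-\xi_j)-\Theta(\zeta-\xi_j'))$, where
$$\Theta(\zeta)=\log\Big|2\sinh\frac\zeta2\prod_{m\geq1}(1-e^{\zeta-mt})(1-e^{-\zeta-mt})\Big|-\frac{(\re\zeta)^2}{2t}$$
is the Green function of $\C/\Gamma$. Set $\rho(\zeta)=\min(1,\operatorname{dist}(\zeta,\Gamma))$. For $|\re\zeta|\leq t/2$ we have, uniformly in $t$,
$$\Theta(\zeta)=\log\rho(\zeta)+\frac{|\re\zeta|}2-\frac{(\re\zeta)^2}{2t}+O(1).$$
So $\Theta-\log\rho$ changes by $O(1)$ between points at bounded distance. After translating the line by a multiple of $2\pi i$, we can choose a unit segment $I$ on it within distance $5$ of $\zeta$. The mean of $\log\rho$ over any unit segment is $O(1)$. Moreover, $\log\rho(\zeta-\xi_j)\leq0$ and $\log\rho(\zeta-\xi_j')=0$. Hence $\log|G(\zeta)|$ exceeds the mean of $\log|G|$ over $I$ by at most $O(n)$.\qed

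\subsection{The two point function of a primary vector}
We now assume that $v$ is a Hermitian unit vector of weight $h$ which is orthogonal to $C_2(V)$. The orthogonality is used only through the following lemma.

\begin{lemma}\label{orth}
(1) If $a$ is homogeneous, then $a_{(n)}v=0$ for $n\geq2\wt a$.\\
(2) If $u,u'$ are eigenvectors of $\Lambda$ with eigenvalues $l,l'$ and $l+l'<h$, then $(v_nu,u')=0$ for all $n$.
\end{lemma}
\pf If $m>\wt a$, then $(a^*)_{-m}V\subset C_2(V)$, and so $a_mv=0$ by (\ref{adjoint}). This is (1). By (\ref{primary}), it is enough to prove (2) for primary $u,u'$. In this case (\ref{skew}) gives
$$|(Y(v,1)u,u')|=|(u_{h-l'}v,u')|,$$
which is zero because $h-l'>l=\wt u$.\qed

\vskip.25cm
For $s>0$, consider the self-adjoint operator $A=e^{-sL(0)}Y(v,1)e^{-sL(0)}$ and its blocks $A_{mn}:V_n\to V_m$. Writing $\|\cdot\|_2$ for the Hilbert-Schmidt norm, set
$$F(s)=\tr A^2=\sum_{m,n}\|A_{mn}\|_2^2.$$
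By Theorem \ref{growth}, the terms decay exponentially in $m+n$. Also $F(s)\geq\|A_{h0}\|_2^2=e^{-2sh}$.

\begin{proposition}\label{fast}
If $hs^2\geq100c$, then
$$-\frac d{ds}\log\big(s^{2h}F(s)\big)\geq\frac h7.$$
\end{proposition}
\pf The left hand side is $4\eta$, where $\eta=F^{-1}\tr(L(0)A^2)-\frac h{2s}$. By (\ref{primary}),
$$L(m)A=e^{-2ms}AL(m)+e^{-ms}\big(hmA+[L(0),A]\big).$$
Multiplying by $A$ and taking the trace, we get $\tr(L(m)A^2)=\frac{hm}{2\sinh ms}F$ for $m\neq0$. Let $T=F^{-1}\sum_uT_{Au}$, where $u$ runs over a homogeneous orthonormal basis of $V$. Then $T=\eta+hJ^2$, where $J>0$ is given by Poisson summation:
$$J(\theta)^2=\frac1{2s}+\sum_{m\neq0}\frac{me^{im\theta}}{2\sinh ms}=\frac{\pi^2}{4s^2}\sum_{n\in\Z}\cosh^{-2}\frac{\pi(\theta+2\pi n)}{2s}.$$
It follows that $|J'|\leq\frac\pi{2s}J$ and
$$\langle J\rangle\leq\frac1{4s}\int_\R\frac{d\theta}{\cosh(\pi\theta/2s)}=\frac12.$$

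Let $Q_l$ be the spectral projections of $\Lambda$. Since $A$ is self-adjoint, Lemma \ref{orth} (2) gives
$$\tr(\Lambda A^2)=\sum_{l,l'}\frac{l+l'}2\|Q_lAQ_{l'}\|_2^2\geq\frac h2F.$$
Take $g=(J+\frac14)^{-1}$. Then $g\leq4$, $\langle gJ^2\rangle\leq\frac12$, $\langle1/g\rangle\leq\frac34$ and $g'^2/g\leq\pi^2/s^2$. Applying Proposition \ref{qei} (1) to the vectors $Au$ and summing, we obtain
$$\eta\langle g\rangle+\frac h2\geq\frac{2h}3-\frac{\pi^2c}{24s^2}.$$
By assumption, this gives $\eta\langle g\rangle\geq h/7$. Hence $4\eta\geq h/7$.\qed

\subsection{A bound for the conformal weight}
In this subsection, we shall compare Proposition \ref{fast} with the relation (\ref{relation}).

\begin{theorem}\label{bounded}
Assume that $[\w]$ is algebraic in $A(V)$. Then the even primary vectors orthogonal to $C_2(V)$ have bounded weights.
\end{theorem}
\pf Suppose not. Since $C_2(V)$ is $\phi$-stable, there are Hermitian unit vectors $v\perp C_2(V)$ of arbitrarily large weight $h$. For such a vector we set
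$$t_0=(\log h)^2,\quad t\in[t_0,t_0+1],\quad\beta=\frac{4\pi^2}t,\quad s=\frac\beta4,\quad\sigma=\frac\beta{2\pi i},\quad\zeta_0=\frac{t_0+\pi i}2.$$
We write $X\preceq X'$ if $|X|\leq h^K|X'|$ for all large $h$, where $K$ and the threshold for $h$ do not depend on $v$ or $t$. They may depend on fixed vectors of $V$, such as those in (\ref{relation}). For large $h$ we have $1/h\leq s\leq1$, $|\sigma|\leq1$ and $hs^2\geq100c$.

Fix a square root of $\sigma$. For even $b$, define
$$\Phi_t(b)=S(\sigma^{L(0)}b,\sigma\zeta_0;\ \sigma^hv,\tfrac\beta2;\ \sigma^hv,0),$$
and for $a,b$ of the same parity, define
$$G_{a,b}(\zeta)=S(\sigma^{L(0)}a,\sigma(\zeta_0+\zeta);\ \sigma^{L(0)}b,\sigma\zeta_0;\ \sigma^hv,\tfrac\beta2;\ \sigma^hv,0).$$
Note that $\re(\sigma\zeta_0)=\beta/4$ and
\begin{equation}\label{phi1}
\Phi_t(\1)=\sigma^{2h}e^{\beta c/24}F(s)\neq0.
\end{equation}
By Lemma \ref{trace}, $G_{a,b}$ is periodic up to sign under $t\Z+2\pi i\Z$, and its Laurent expansion at $0$ is $\Phi_t(Y(a,\zeta)b)$. Its poles are congruent to $0$, $-\zeta_0$ and $\pi i-\zeta_0$. By Lemma \ref{orth} (1), their orders are bounded independently of $v$.

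We first prove that for every fixed $k\geq0$,
\begin{equation}\label{moment}
\sum_{m,n}(1+m+n)^k\|A_{mn}\|_2^2\preceq F(s).
\end{equation}
By Theorem \ref{growth} and $s\geq1/h$, there are constants $C,C',K$ such that
$$F(s/2)\leq\sum_{m,n}e^{Cn^{2/3}}(2+h+m+n)^{2K(1+h)}e^{-s(m+n)}\leq e^{C'h^2}.$$
So for large $h$, the terms of (\ref{moment}) with $m+n>h^4$ contribute at most
$$F(s/2)\sup_{y\geq h^4}(1+y)^ke^{-sy}\leq e^{C'h^2-h^3/2}\leq e^{-2h}\leq F(s).$$
The other terms contribute at most $(1+h^4)^kF(s)$. This proves (\ref{moment}).

We next prove that for fixed $a,b$,
\begin{equation}\label{Gbound}
\Phi_t(b)\preceq\Phi_t(\1),\qquad\sup_{\re\zeta=\pm t_0/4}|G_{a,b}(\zeta)|\preceq\Phi_t(\1).
\end{equation}
If $\im\zeta=\pi$, the four points have real parts $3s,s,2s,0$. So for some real $\theta,\theta'$,
$$G_{a,b}(\zeta)=\sigma^{2h}e^{\beta c/24}\tr\big(\Y(\sigma^{L(0)}a,i\theta)\,A\,\Y(\sigma^{L(0)}b,i\theta')\,A\big),$$
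where the trace is summed over blocks. By Theorem \ref{growth}, the blocks $V_n\to V_m$ of the two fields have norm at most $C(1+m)^k(1+n)^k$, with $C,k$ depending only on $a,b$. Hence the trace has absolute value at most
$$C^2\Big(\sum_{m,n}(1+m)^k(1+n)^k\|A_{mn}\|_2\Big)^2,$$
which is $\preceq F(s)$ by the Cauchy-Schwarz inequality and (\ref{moment}). Thus $G_{a,b}\preceq\Phi_t(\1)$ uniformly on the line $\im\zeta=\pi$. Taking $a=\1$ gives the first estimate in (\ref{Gbound}). The lines $\re\zeta=\pm t_0/4$ are at distance at least $t_0/4$ from the poles, so Lemma \ref{elliptic} gives the second.

We now show that $\Phi_t$ almost vanishes on the last sum in (\ref{relation}). The function $k_aG_{a,b}$ is $2\pi i$-periodic, and its only poles in the strip $|\re\zeta|\leq t_0/4$ lie in $2\pi i\Z$. So its residue at $0$ is the difference of its mean values on the two boundary lines. On these lines $k_a=O(e^{-t_0/8})$. Hence by (\ref{Gbound}),
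\begin{equation}\label{small}
\Phi_t\big(\Res_\zeta k_a(\zeta)Y(a,\zeta)b\big)\preceq e^{-t_0/8}\Phi_t(\1).
\end{equation}
The function $\frac{e^\zeta}{e^\zeta-1}$ is $1+O(e^{-t_0/4})$ on the right boundary line and $O(e^{-t_0/4})$ on the left one. So the same argument, applied to (\ref{wj}), gives
\begin{equation}\label{step}
\Phi_t(w_{j+1})-\frac1{2\pi i}\int_{t_0/4}^{t_0/4+2\pi i}G_{\w,w_j}(\zeta)\,d\zeta\preceq e^{-t_0/8}\Phi_t(\1).
\end{equation}

We proceed to prove that for every even $b$,
\begin{equation}\label{ward}
\frac1{2\pi i}\int_{t_0/4}^{t_0/4+2\pi i}G_{\w,b}(\zeta)\,d\zeta=-\frac d{dt}\Phi_t(b).
\end{equation}
We may assume that $b$ is homogeneous. Set $W=\wt b+2h$ and
$$S_0=S(b,z_1;v,z_2;v,z_3),\qquad S_1(z)=S(\w,z;b,z_1;v,z_2;v,z_3),$$
where $(z_1,z_2,z_3)=(\sigma\zeta_0,\sigma\pi i,0)$. Consider the rectangle
$$-\frac\beta4\leq\re z\leq\frac{3\beta}4,\qquad-\frac{3\pi t_0}{2t}\leq\im z\leq2\pi-\frac{3\pi t_0}{2t}.$$
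It contains $z_1,z_2,z_3$. Its lower side $I$, oriented to the right, corresponds to one period of the line $\re\zeta=t_0/4$. The residues of $zS_1(z)$ in the rectangle add up to $(W+\sum_jz_j\partial_{z_j})S_0$. The mean value of $S_1$ on a vertical side is obtained by inserting $L(0)-\frac c{24}$ in the trace, so it is $-\partial_\beta S_0$. Since $S_1$ is elliptic, the residue theorem gives
$$\int_IS_1(z)\,dz=-\Big(\beta\partial_\beta+W+\sum_jz_j\partial_{z_j}\Big)S_0.$$
Now $\Phi_t(b)=\sigma^WS_0$, and $\sigma$ and the $z_j$ are proportional to $\beta$. Therefore,
$$\sigma^W\int_IS_1(z)\,dz=-\beta\frac d{d\beta}\Phi_t(b)=t\frac d{dt}\Phi_t(b).$$
Since $G_{\w,b}\,d\zeta=\sigma^{W+1}S_1\,dz$ and $\sigma t=-2\pi i$, this is (\ref{ward}).

Finally, consider the vector $y(t)=(\Phi_t(w_0),\cdots,\Phi_t(w_{p-1}))$, whose first entry is $\Phi_t(\1)$. Note that $e^{-t_0/8}$ tends to zero faster than any power of $h$. So (\ref{relation}), (\ref{small}), (\ref{step}) and (\ref{ward}) imply that $\|y'(t)\|\leq C\|y(t)\|$ on $[t_0,t_0+1]$ for large $h$, where $C$ depends only on $p$ and the $\gamma_j$. By Gronwall's inequality and (\ref{Gbound}),
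$$|\Phi_{t_0+1}(\1)|\leq e^C\|y(t_0)\|\preceq\Phi_{t_0}(\1).$$
However, $s=\pi^2/t$, so (\ref{phi1}) and Proposition \ref{fast} give
$$\frac d{dt}\log|\Phi_t(\1)|\geq\frac{\pi^2}{t^2}\Big(\frac h7-\frac c6\Big)\geq\frac h{(t_0+1)^2}$$
for large $h$. Hence $\exp\big(h/(1+\log^2h)^2\big)$ is bounded by a fixed power of $h$. This is impossible for large $h$.\qed

\section{$C_2$-cofiniteness of unitary vertex operator superalgebras}
\subsection{A characterization of $C_2$-cofiniteness}
In this subsection, we pass from primary vectors to the whole of $V/C_2(V)$ by taking tensor squares.

\begin{theorem}\label{equiv}
For a unitary vertex operator superalgebra $V$, the following conditions are equivalent:\\
(1) $V$ is $C_2$-cofinite;\\
(2) $A(V)$ is finite dimensional;\\
(3) $V$ has at most countably many inequivalent irreducible admissible modules;\\
(4) $[\w]$ is algebraic in $A(V)$.
\end{theorem}
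\pf The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) follow from the facts recalled in Section 2.

Assume (3). Since $A(V)$ has countable dimension, the central element $[\w]$ acts as a scalar on each simple module. For $\lambda$ outside the countable set of these scalars, $[\w]-\lambda$ lies in no maximal left ideal, so it is invertible. The uncountably many inverses are linearly dependent. Clearing denominators in a linear relation among them gives (4).

Now assume (4). The Zhu algebra and the subspace $C_2(V)$ are compatible with finite direct sums. So by Theorem \ref{AL}, we may assume that $V$ is simple. Let $\mathcal C$ be the class of unitary simple vertex operator superalgebras which satisfy (4). For $U\in\mathcal C$, write $\overline U=U/C_2(U)$.

We first observe that $U\otimes U\in\mathcal C$. It is unitary with one-dimensional weight zero space, hence simple. The two embeddings of $U$ induce homomorphisms $A(U)\to A(U\otimes U)$, so $[\w\otimes\1]$ and $[\1\otimes\w]$ are algebraic. They commute because their sum is central, and hence their sum is algebraic. Moreover, $(a\otimes b)_{(-2)}$ acts as $\sum_n\pm a_{(n)}\otimes b_{(-3-n)}$, and one of the two indices in each term is at most $-2$. It follows that
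$$C_2(U\otimes U)=C_2(U)\otimes U+U\otimes C_2(U),\qquad\overline{U\otimes U}=\overline U\otimes\overline U.$$

Let $v$ be a homogeneous vector orthogonal to $C_2(U)+L(-2)U$. Then $L(1)v=L(2)v=0$, so $v$ is primary. Thus $v\otimes v$ is an even primary vector orthogonal to $C_2(U\otimes U)$. By Theorem \ref{bounded}, the weight of $v$ is bounded. Therefore $\overline U/\w\overline U$ is finite dimensional, and induction on the weight shows that $\overline U$ is a finitely generated $\C[\w]$-module. In particular,
$$\sum_{m\leq n}\dim\overline U_m=O(n).$$

We apply this to $U=V$ and $U=V\otimes V$. If $\w$ were not nilpotent in $\overline V$, the vectors $\w^i\otimes\w^j$ would be linearly independent in $\overline{V\otimes V}$. Then the sum above would grow at least quadratically for $U=V\otimes V$. So $\w$ is nilpotent in $\overline V$, and the finitely generated $\C[\w]$-module $\overline V$ is finite dimensional.\qed

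\begin{remark}
The relation between the size of $A(V)$ and that of $V/C_2(V)$ has been considered in \cite{GG}, \cite{A}. The equivalence of (1) and (3) is analogous to the dichotomy of Longo and Xu \cite{LX}, by which a split diffeomorphism covariant net whose irreducible sectors have finite index is either completely rational or has uncountably many irreducible sectors.
\end{remark}

\subsection{Rationality and regularity}
The Zhu algebra of a rational vertex operator superalgebra is finite dimensional. So Theorem \ref{equiv} gives Zhu's conjecture in the unitary case.

\begin{theorem}\label{main}
Every rational unitary vertex operator superalgebra is $C_2$-cofinite.
\end{theorem}

The conjecture of Dong, Li and Mason follows in the same generality.

\begin{corollary}\label{regular}
Every rational unitary vertex operator algebra $V$ is regular. If $V$ is simple, its ordinary modules form a modular tensor category.
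\end{corollary}
\pf By Theorem \ref{AL}, we may assume that $V$ is simple and of CFT type. A rational and $C_2$-cofinite vertex operator algebra of CFT type is regular \cite{ABD}, so the first assertion follows from Theorem \ref{main}. By Proposition 2.3 of \cite{AL}, $V$ is self-dual. The modules of a simple, self-dual, rational and $C_2$-cofinite vertex operator algebra of CFT type form a modular tensor category \cite{H}.\qed

\begin{remark}
The conclusion of Theorem \ref{main} was obtained in \cite{SY} for certain vertex operator algebras generated in low conformal weights. By Theorem \ref{main}, the hypothesis of $C_2$-cofiniteness can be removed from any result on rational unitary vertex operator algebras, including those of \cite{O}.
\end{remark}

\end{document}
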